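\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal{W}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Global-in-time tight-binding approximation and asymptotic stability of gap solitons for the three-dimensional Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the discrete nonlinear Schr\"odinger equation approximates the cubic Gross--Pitaevskii equation in a deep three-dimensional optical lattice for all positive times. This holds along every lattice solution that resolves into radiation and at most one linearly stable soliton, where stability means local energy decay. Each such lattice soliton gives an asymptotically stable soliton of the continuous equation, also in a finite spectral gap. The hypotheses are verified for large single-site solitons and for single-site initial data. The main tool is a dispersive bound for Hill operators with explicit dependence on the potential.
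\end{abstract}

\section{Introduction}

This paper concerns the Gross--Pitaevskii (GP) equation in a three-dimensional optical lattice,
\begin{equation}\label{GP}
i u_t = Hu+\sigma|u|^2u,\qquad H=-\Delta+V(x_1)+V(x_2)+V(x_3),
\end{equation}
where $u:\R^3\times\R_+\to\mathbb C$, $\sigma=\pm1$, and
\begin{equation}\label{V}
V(x)=\eps^{-2}V_0(\eps x).
\end{equation}
The function $V_0$ is real-analytic, $1$-periodic and positive outside $\Z$, with $V_0(0)=0$ and $V_0''(0)=2$. The standard example is $V_0(x)=\pi^{-2}\sin^2(\pi x)$. A dilation turns (\ref{V}) into the potential $\eps^{-4}V_0$ of unit period, so that $\eps\to0$ is the limit of a deep lattice. The width of the lowest band of $H$ is then of an exponentially small order $\mu$. The tight-binding approximation \cite{AKKS} predicts that, in the slow time $T=\mu t$, the amplitudes in the wells obey the discrete nonlinear Schr\"odinger (DNLS) equation
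\begin{equation}\label{DNLS}
i\dot\phi=A_0\phi+\sigma|\phi|^2\phi,\qquad (A_0\phi)_n=-\sum_{|m-n|=1}\phi_m,\quad n\in\Z^3 .
\end{equation}

In one dimension, this reduction was justified for stationary solutions in \cite{PSM}, and for times $t\le T_0/\mu$ by Pelinovsky and Schneider \cite{PS} (piecewise-constant potentials) and Sacchetti \cite{Sa} (smooth potentials). Finite-time results are also known for finitely many wells \cite{BS} and for planar lattices \cite{ACZ}. In \cite{PS}, the restriction to finite times is attributed to the conservative nature of the GP equation: nothing damps the waves that the nonlinearity sends into the higher bands. Because of this restriction, the predictions of the DNLS equation about large times, such as self-trapping \cite{TS} and stability of solitons, could not be transferred to the GP equation. The question is most pressing for $\sigma=+1$. The solitons then lie in a finite gap \cite{Pa}, and the Hessian of the action has infinitely many directions of each sign, so that the usual variational proof of stability is not available.

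We remove the restriction to finite times for equation (\ref{GP}). If a solution of (\ref{DNLS}), of any size, resolves into radiation and at most one stable soliton, then the corresponding solution of (\ref{GP}) resolves in the same way, and the two stay close for all $t\ge0$ up to a phase (Theorem \ref{main}). Stable lattice solitons generate asymptotically stable solitons of (\ref{GP}), with a basin of attraction whose relative size does not depend on $\eps$ (Theorem \ref{stab}). Large single-site solitons satisfy the hypotheses (Theorem \ref{single}), so that a sufficiently large condensate loaded into one well remains trapped forever.

To our knowledge, no nonlinear stability theorem was available for solitons in a finite gap of a purely periodic Schr\"odinger operator. The closest results concern ground states in one dimension, for finite-band potentials and high-power nonlinearities \cite{CV}, and lattice models near the anti-continuum limit \cite{Ba,MY}.

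In our analysis, dispersion takes the place of damping. In three dimensions the local decay of linear waves is integrable in time, and all higher bands disperse much faster than the lowest one. The difficulty is to prove this for infinitely many bands, uniformly in $\eps$. For a fixed periodic potential on the line, the $t^{-1/3}$ decay is due to Firsova \cite{Fi} (finitely many bands) and Cuccagna \cite{Cu} (smooth potentials). We prove a cell-to-cell bound for every bounded potential, with constants that depend explicitly on its height and on the band widths. The positivity of the third derivative of the quasimomentum, on which we build, was exploited in \cite{Ko,DFY}. The nonlinear part uses the modulation method \cite{SW}. It treats the time-dependent phase as in \cite{Be}, and a large soliton as a Dirichlet condition as in \cite{Ba,MY}.

Throughout, $\la n\ra=(1+|n|^2)^{1/2}$, and $\la f,g\ra$ is the inner product of $L^2$ or $\ell^2$, linear in $f$. The constants $c,C>0$ and those implied by $\lesssim$ do not depend on $\eps$, which is always taken small. The symbol $o(1)$ refers to $\eps\to0$.

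Section 2 sets up the Wannier function decomposition and ends with the main theorems. The dispersive bounds are obtained in Section 3. Theorems \ref{main} and \ref{stab} are proved in Section 4, and Theorem \ref{single} in Section 5.

\section{Wannier function decomposition and main results}

We use the standard Floquet theory of $h=-\partial_x^2+V(x)$ \cite{RS}. Let $h(k)$ be this operator on one period, with the boundary condition of Floquet multiplier $e^{ik}$. Its eigenvalues $E_l(k)$, $l\ge1$, fill the bands $I_l$, and $P_l(k)$ are the eigenprojections. The trace $D(z)$ of the monodromy matrix is strictly monotone on each band and satisfies
\begin{equation}\label{prod}
D(E_l(k))=2\cos k,\qquad D(z)=D(0)\prod_{j\ge1}\Big(1-\frac z{z_j}\Big),\qquad z_j=E_j(\pi/2).
\end{equation}
We put $\mu_l=1/|D'(z_l)|$ and $\mu=\mu_1$. Let $\gamma(z)\ge0$ be the logarithm of the spectral radius of the monodromy matrix.

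We record two elementary bounds for the equation $hy=Ey$ with real $E$. First, for any positive Lipschitz function $\kappa$, differentiation gives
\begin{equation}\label{up}
\Big|\frac{d}{dx}\log\sqrt{\kappa^2|y|^2+|y'|^2}\Big|\le\frac{|\kappa'|}{\kappa}+\frac{|\kappa^2+V-E|}{2\kappa}.
\end{equation}
Second, if $V>E$ almost everywhere, the growing Floquet solution $y$ has a positive periodic logarithmic derivative $\rho$, and $\rho'+\rho^2=V-E$. Dividing by $\rho$ and integrating over a period, we find $\int\rho=\int(V-E)/\rho$. Hence
\begin{equation}\label{low}
\gamma(E)=\frac12\int\Big(\rho+\frac{V-E}{\rho}\Big)dx\ge\int\sqrt{V-E}\,dx .
\end{equation}

The asymptotics of a fixed band are classical \cite{Ha}. We need a statement that covers all bands, and we include the proof.

\begin{proposition}\label{bands}
For the potential (\ref{V}) and each fixed $l$, the following hold.
\begin{itemize}
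\item[(i)] (band separation) $z_l\to2l-1$ and $\mu_l\le e^{-c/\eps^2}$.
\item[(ii)] (nearest-neighbor hopping) $E_l(k)=z_l+\mu_l\big(2(-1)^l\cos k+o(1)\big)$, where the error is analytic and uniformly small for $|\im k|\le1$.
\item[(iii)] (wider higher bands) $\mu/\mu_l\to0$ if $l\ge2$.
\end{itemize}
Moreover, there is an $\eps$-independent $l_*$ such that $|I_l|\ge\eps^{-17}\mu$ for all $l>l_*$.
\end{proposition}

\begin{proof}
On the cell $|x|\le1/(2\eps)$ we have $cx^2\le V\le Cx^2$, and $V\to x^2$ locally uniformly. The min--max principle gives $z_l\to2l-1$. Neumann bracketing shows that at most $C\min(E,\sqrt E/\eps)$ of the $z_j$ lie below $E\ge1$, so that $\sum z_j^{-1}\lesssim|\log\eps|$. Let $d(E)=\int\sqrt{(V-E)_+}\,dx$ over a period; note that $d(0)=c\eps^{-2}$. By (\ref{prod}) and (\ref{low}),
\begin{equation}\label{mu}
\mu_l^{-1}\ge\eps^{C_l}D(0)\ge\eps^{C_l}e^{d(0)},
\end{equation}
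which proves (i). For bounded complex $\zeta$, (\ref{prod}) also gives
$$D(z_l+\mu_l\zeta)=(-1)^l\zeta\,\big(1+O(\mu_l|\log\eps|)\big),$$
and (ii) follows by inversion. Next,
$$\frac{\mu}{\mu_l}=\prod_{j\ne1,l}\frac{|z_j-z_l|}{z_j-z_1}.$$
The factors converge to $|j-l|/(j-1)$, and those with $j>l$ are less than one. The product of the limits diverges to zero, which proves (iii).

For the last statement, use (\ref{up}) with $\kappa^2=|V-E|+\eps^2$. Since $V_0$ has finitely many critical points in a period, $\int|\kappa'|/\kappa\lesssim|\log\eps|$ uniformly in $E$. The last term of (\ref{up}) is at most $\sqrt{(V-E)_+}+\eps/2$. Duhamel's formula for the $E$-derivative of the monodromy matrix then gives $|D'(E)|\le\eps^{-C}e^{d(E)}$, with $C$ independent of $E$. For fixed $E_*>0$ and small $\eps$,
$$d(0)-d(E_*)\ge\int_{V>E_*}\frac{E_*\,dx}{2\sqrt V}\ge cE_*|\log\eps| .$$
Since $D$ changes by $4$ across a band, (\ref{mu}) shows that every band in $[E_*,\infty)$ has length at least $\eps^{C+C_1-cE_*}\mu$. We choose $E_*$ large and then $l_*$ with $2l_*-1>E_*$.
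\end{proof}

In dimension one or three, let $\chi_n$ be the indicator function of the cell $Q_n$ of side $1/\eps$ centered at $n/\eps$. Let $g$ be the normalized product of $e^{-x^2/2}$ with a fixed smooth cutoff in $\eps x$, which equals one near zero and is supported inside $Q_0$. Then $\|(h-1)g\|_{L^2}\to0$.

\begin{proposition}\label{wannier}
There is a real function $w$ whose translates by $\eps^{-1}\Z$ form an orthonormal basis of the spectral subspace of $h$ for $I_1$, and
$$\|\chi_n(w-g)\|_{L^2}+\|\chi_n(h+1)(w-g)\|_{L^2}\le o(1)\,e^{-|n|},\qquad n\in\Z.$$
\end{proposition}

\begin{proof}
Let $|\re k|\le\pi$ and $|\im k|\le1$. Conjugation by $e^{i\eps kx}$, which is bounded above and below on $Q_0$, turns $h(k)$ into a perturbation of $h(0)$ of relative size $O(\eps)$. Hence $(h(k)-z)^{-1}$ is analytic in $k$ and bounded on $|z-1|=1$. As $g$ belongs to the domain of $h(k)$, the Riesz formula gives $P_1(k)g=g+o(1)$. Define $w$ by its Floquet transform
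$$\hat w(k)=P_1(k)g\,/\,\la P_1(k)g,g\ra^{1/2}.$$
This is periodic in $k$. For real $k$ it is a unit eigenvector, and $\hat w(-k)=\overline{\hat w(k)}$. Both $\hat w-g$ and $(h(k)+1)(\hat w-g)=(E_1(k)+1)\hat w-(h+1)g$ are $o(1)$ in the strip. Shifting the contour in the inversion formula gives the bound.
\end{proof}

For $n\in\Z^3$ let $w_n(x)=\prod_jw(x_j-n_j/\eps)$, and put
$$\W a=\sum_n a_nw_n,\qquad \Pi=\W\W^*,\qquad\Pi^\perp=1-\Pi,\qquad\beta=\|w_0\|_{L^4}^4 .$$
Thus $\Pi$ projects onto the lowest band of $H$. This band tends to the point $3$, while the rest of the spectrum lies above $5-o(1)$. The substitution
$$u(x,t)=(\mu/\beta)^{1/2}e^{-3iz_1t}\,\psi(x,T),\qquad T=\mu t,$$
transforms (\ref{GP}) exactly into
\begin{equation}\label{psi}
i\dot\psi=A\psi+\N(\psi),\qquad A=\frac{H-3z_1}{\mu},\qquad \N(\psi)=\frac\sigma\beta|\psi|^2\psi .
\end{equation}
By Proposition \ref{bands}(ii), the convolution $A_\eps=\W^*A\W$ differs from $A_0$ by a kernel of size $o(1)e^{-|n|}$.

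We measure a function $f$ through the sequence $\|\chi_n(H+1)f\|_{L^2}$. Its $\ell^p$ norm is denoted by $\|f\|_p$ and defines the space $X^p$. Its norm in $\ell^2_s=\la n\ra^{-s}\ell^2$ defines $X_s$. We abbreviate $X_\pm=X_{\pm5}$ and $\ell_\pm=\ell^2_{\pm5}$, with norms $\|\cdot\|_\pm$. Note that $\|f\|_-\lesssim\|f\|_\infty\le\|f\|_2$.

\begin{lemma}\label{algebra}
The following hold uniformly in $\eps$.
\begin{itemize}
\item[(i)] $\|f\|_{H^2(Q_n)}\lesssim\sum_me^{-|n-m|}\|\chi_m(H+1)f\|_{L^2}$. The maps $\W$ and $\W^*$ are bounded between $\ell^p$ and $X^p$, and between $\ell^2_s$ and $X_s$.
\item[(ii)] The form $\N(f_1,f_2,f_3)=\sigma\beta^{-1}f_1\bar f_2f_3$ obeys, in the spaces $X^p$ and $X_s$ and up to constants, the H\"older inequalities valid for products of sequences. The form $\W^*\N(\W a^1,\W a^2,\W a^3)-\sigma a^1\overline{a^2}a^3$ of three sequences obeys them with constant $o(1)$.
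\item[(iii)] For bounded $\omega$, the operator $(A-\omega)^{-1}\Pi^\perp$ has norm $O(\mu)$ on $X_s$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $H=-\Delta+U$. Since $U\ge0$ and $|\Delta U|\le C$, the identity
$$\|Hf\|^2_{L^2}=\|\Delta f\|^2_{L^2}+\|Uf\|^2_{L^2}+\int\big(2U|\nabla f|^2-\Delta U\,|f|^2\big)dx$$
gives $\|f\|_{H^2}\lesssim\|f\|_2$. If the first and second derivatives of $\varphi$ are $O(\eps)$, then $e^\varphi He^{-\varphi}-H$ has relative size $O(\eps)$. Resolvent bounds at a fixed distance from the spectrum therefore persist with the weight $e^\varphi$. The choice $\varphi=-\la\eps x-n\ra$ gives the first claim of (i), and the second follows from Proposition \ref{wannier}. The choice $\varphi=s\log\la\eps x\ra$ gives (iii), because
$$(H-E)^{-1}\Pi^\perp=\frac1{2\pi i}\oint_{|z-3|=1}\frac{(H-z)^{-1}}{z-E}\,dz,\qquad E=3z_1+\mu\omega .$$

By Proposition \ref{wannier}, $\beta$ has a positive limit. The first claim of (ii) follows from (i), the uniform embeddings of $H^2(Q_n)$ into $L^\infty$ and $W^{1,4}$, and
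$$H(f_1f)=fHf_1-2\nabla f_1\cdot\nabla f-f_1\Delta f,\qquad f=\bar f_2f_3 .$$
For the second claim, replacing $w$ by $g$ changes $\W$, $\W^*$ and $\beta$ by $o(1)$. After this replacement the form vanishes, since the translates of $g$ have disjoint supports.
\end{proof}

In particular, $\|f\|_\infty$ controls the supremum of $|f|$. By the contraction principle, (\ref{psi}) is locally well posed in $X^2=H^2(\R^3)$, and a solution continues as long as $\|\psi\|_2$ stays bounded. Equation (\ref{DNLS}) is globally well posed in $\ell^2$ and conserves the norm.

A \emph{lattice soliton} is a real nonzero $\Phi\in\ell^2$ such that $A_0\Phi+\sigma\Phi^3=\omega_*\Phi$ with $|\omega_*|>6$. It decays exponentially. Put $L_+=A_0-\omega_*+3\sigma\Phi^2$.

\begin{definition}
A lattice soliton is called \emph{stable} if it has two properties.
\begin{itemize}
\item[(S1)] $L_+$ is invertible on $\ell^2$, and $\Phi'=L_+^{-1}\Phi$ satisfies $\la\Phi,\Phi'\ra\ne0$.
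\item[(S2)] The solutions of the linearized DNLS equation
\begin{equation}\label{lin}
i\dot a=(A_0-\omega_*)a+\sigma\Phi^2(2a+\bar a)+F,\qquad a(0)=0,
\end{equation}
satisfy, on every interval $[0,T_1]$ and with a constant independent of $T_1$,
$$\|a\|_{L^2\ell_-}\lesssim\|F\|_{L^2\ell_+}+\|\re\la a,\Phi\ra\|_{L^2}+\|\im\la a,\Phi'\ra\|_{L^2}.$$
\end{itemize}
\end{definition}

Property (S2) is local energy decay modulo the two neutral modes $i\Phi$ and $\Phi'$. It rules out unstable eigenvalues and internal modes. Both properties refer to the lattice equation only. By (S1), $\Phi$ continues to a smooth family $\Phi_\omega\in\ell^2_{10}$ on a compact interval $J$ around $\omega_*$, on which $\la\Phi_\omega,\partial_\omega\Phi_\omega\ra\neq0$. Here we use that the inverse of a bounded finite-range operator has an exponentially decaying kernel.

\begin{lemma}\label{soliton}
If $J$ is small enough, there are real solutions $\Psi_\omega$, $\omega\in J$, of $A\Psi+\N(\Psi)=\omega\Psi$ such that $\Psi_\omega-\W\Phi_\omega\to0$ in $C^2(J,X_{10})$.
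\end{lemma}

\begin{proof}
Write $\Psi=\W a+\xi$ with $\Pi\xi=0$. By Lemma \ref{algebra}, the equation $\xi=-(A-\omega)^{-1}\Pi^\perp\N(\W a+\xi)$ has a solution $\xi(a,\omega)$ that is $O(\mu)$ in $C^3$ on bounded sets. The remaining equation $(A_\eps-\omega)a+\W^*\N(\W a+\xi)=0$ is then an $o(1)$ perturbation in $C^3$ of the stationary DNLS equation. The implicit function theorem applies by (S1).
\end{proof}

The standing wave of (\ref{GP}) with profile $\Psi_\omega$ has frequency $3z_1+\mu\omega$. This frequency lies in the first finite gap of $H$ if $\omega>6$, and below the spectrum if $\omega<-6$. We now state the main results. When $\Phi=0$, we put $\Psi_\omega=0$ and ignore the statements about $\omega$.

\begin{theorem}\label{main}
Let $\Phi$ be zero or a stable lattice soliton. Let $\phi$ be a solution of (\ref{DNLS}) such that
\begin{equation}\label{resolve}
\lim_{T\to\infty}\big\|\phi(T)-e^{-i\theta_0(T)}\Phi-e^{-iTA_0}\phi_+\big\|_{\ell^2}=0
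\end{equation}
for some $\phi_+\in\ell^2$ and some real function $\theta_0$. Let $\psi$ solve (\ref{psi}) with $\|\psi(0)-\W\phi(0)\|_2\to0$ as $\eps\to0$. Then, for small $\eps$, the solution $\psi$ exists for all $T\ge0$, and
\begin{equation}\label{uniform}
\lim_{\eps\to0}\ \sup_{T\ge0}\ \inf_{\vartheta\in\R}\ \big\|\psi(T)-e^{i\vartheta}\W\phi(T)\big\|_p=0,\qquad2<p\le\infty .
\end{equation}
If $\Phi=0$, one can take $\vartheta=0$. Moreover, there are $\omega_+\in J$, $\psi_+\in X^2$ and a real function $\theta$ such that
\begin{equation}\label{scatter}
\lim_{T\to\infty}\big\|\psi(T)-e^{-i\theta(T)}\Psi_{\omega_+}-e^{-iTA}\psi_+\big\|_2=0,
\end{equation}
and $|\omega_+-\omega_*|+\|\psi_+-\W\phi_+\|_2\to0$ as $\eps\to0$.
\end{theorem}

\begin{theorem}\label{stab}
Let $\Phi$ be a stable lattice soliton. There are $\eps_0,\delta_0,C>0$ with the following property. If $\eps<\eps_0$ and $\delta=\|\psi(0)-\Psi_{\omega_*}\|_2\le\delta_0$, then the solution of (\ref{psi}) exists for all $T\geq0$, satisfies (\ref{scatter}), and obeys
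$$|\omega_+-\omega_*|+\|\psi_+\|_2+\sup_{T\ge0}\|\psi(T)-e^{-i\theta(T)}\Psi_{\omega_*}\|_2\le C\delta .$$
\end{theorem}

Let $e_0\in\ell^2$ be the unit sequence supported at $n=0$.

\begin{theorem}\label{single}
For either sign $\sigma$, there are $r_0,\delta_1>0$ such that the following hold.
\begin{itemize}
\item[(i)] For each $r\ge r_0$, there is a stable lattice soliton $\Phi^r=re_0+O(1/r)$ of frequency $\sigma r^2$.
\item[(ii)] If $\|\phi(0)\|_{\ell^2}\le\delta_1$, then (\ref{resolve}) holds with $\Phi=0$.
\item[(iii)] If $\|\phi(0)-r_*e_0\|_{\ell^2}\le\delta_1$ with $r_*\ge r_0+1$, then (\ref{resolve}) holds with $\Phi=\Phi^r$ for some $r$ with $|r-r_*|\le1$.
\end{itemize}
\end{theorem}

Together, these theorems give a statement free of spectral assumptions.

\begin{corollary}
Let $\sigma=+1$, fix $r_*\ge r_0+1$, and let $\eps$ be small. The solution of (\ref{GP}) with $u(0)=r_*(\mu/\beta)^{1/2}w_0$ converges in $H^2(\R^3)$, in the sense of (\ref{scatter}), to the sum of a linear wave and a soliton in the first finite gap of $H$. This soliton is orbitally and asymptotically stable.
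\end{corollary}

\begin{remark}
The phase $\vartheta$ and the condition $p>2$ in (\ref{uniform}) allow for the small errors in the soliton frequency and in the dispersion relation, which accumulate over infinite time. The comparison in $X^2$ is carried by the asymptotic data $(\omega_+,\psi_+)$. We use three dimensions, the separable form of the potential and Proposition \ref{bands}(iii). No global statement is claimed for the one-dimensional model of \cite{PS}.
\end{remark}

\section{Bounds on the linear evolution}

Until the end of the proof of Proposition \ref{hill}, $V$ is an arbitrary measurable $1$-periodic function with $0\le V\le M$, where $M\ge1$. The cells have unit length and \emph{all constants are absolute}.

\begin{proposition}\label{hill}
Let $P_\Lambda$ be the spectral projection of $h$ onto the bands $I_l$, $l\in\Lambda\subset\mathbb N$, and let $\nu=\min(1,\inf_{l\in\Lambda}|I_l|)$. Then
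$$\|\chi_ne^{-ith}P_\Lambda\chi_m\|_{L^2\to L^2}\lesssim\min\Big\{\Big(\frac{M^4}{\nu|t|}\Big)^{1/3},\ \la n-m\ra\Big(\frac{M^2}{\nu|t|}\Big)^{1/2}\Big\}.$$
\end{proposition}

The proof needs one lemma for the phase and one for the amplitude of the Floquet integral. Fix a band $I=I_l$ of length $b$, and let $\D_j$ be the disc of radius $jb$ about its midpoint. Let $E(k)$, $0<k<\pi$, be the increasing one of the functions $E_l(k)$ and $E_l(\pi-k)$. Put $v=dE/dk$. Primes on $v$ denote derivatives in $k$.

\begin{lemma}\label{phase}
The following hold.
\begin{itemize}
\item[(i)] $|D|\le C$ on $\D_{10}$.
\item[(ii)] The function $v$ has at most two intervals of monotonicity, and $cb\sin k\le v\le Cb$.
\item[(iii)] Let $\eta=c\min(b,1)/M$ with $c$ small. Then $(0,\pi)$ splits into at most three intervals, on each of which $|v'|\ge\eta$ or $|v''|\ge\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
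The function $\gamma$ is continuous, positive and harmonic in the upper half-plane, and $O(|z|^{1/2})$ at infinity. It is therefore the Poisson integral of its boundary values, which vanish on the bands. For $E$ inside $I$, put
$$m_j(E)=\frac1\pi\int_\R\frac{\gamma(t)\,dt}{(t-E)^j},\qquad j=2,3,4 .$$
Then $\gamma(E+iy)\le ym_2(E)$. Near $E$ we have $\gamma=|\im k|$, so letting $y\downarrow0$ in the Poisson formula gives $dk/dE=m_2$. Consequently
\begin{equation}\label{v}
v=\frac1{m_2},\qquad v'=-2m_3v^3,\qquad v''=-6m_4v^4+\frac{3(v')^2}{v}.
\end{equation}
Since $dm_3/dE=3m_4>0$, the function $v'$ changes sign at most once.

By the mean value theorem, $m_2(E_*)=\pi/b$ at some $E_*\in I$. Thus $\gamma(E_*+20ib)\le20\pi$. Harnack's inequality bounds $\gamma$, and hence $|D|\le2e^\gamma$, at all points $x+20ib$ with $|x-E_*|\le20b$. By (\ref{prod}), $|D(x+iy)|$ increases with $|y|$. This proves (i), and gives $|D'|\lesssim1/b$ on $\D_9$. It follows that $v=2\sin k/|D'|\ge cb\sin k$. Since $|D|=2\cosh\gamma$ in the gaps, it also follows that
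\begin{equation}\label{sqrt}
\gamma(t)\lesssim\sqrt{|t-E|/b},\qquad E\in I,\quad|t-E|\le2b .
\end{equation}
The points $E(k)$ with $\pi/3\le k\le2\pi/3$ lie at distance at least $cb$ from the ends of $I$, and $m_2\ge1/b$ at one of them, say $E^\circ$. For $t\notin I$ and $E\in I$ we have $|t-E|\lesssim|t-E^\circ|$. Hence $m_2(E)\ge c/b$, which completes (ii).

For (iii) it is enough to prove that
\begin{equation}\label{claim}
|v'|\le\eta\quad\Longrightarrow\quad v''\le-\eta ,
\end{equation}
because $v'$ can then cross the levels $\pm\eta$ only downwards. Let $R=\sqrt{M+E}$. From (\ref{up}) with constant $\kappa$, we get $\gamma(t)\le\sqrt{M+|t|}$ for all $t$, and $\gamma(t)\le M/(2\sqrt t)$ for $t>0$. Therefore
\begin{equation}\label{gam}
\gamma(t)\lesssim M/R\quad(t\ge E-R^2/2),\qquad\gamma(t)\lesssim\sqrt{E-t}\quad(t\le E-R^2/2).
\end{equation}
Assume $|v'|\le\eta$. We fix a small constant $c_0$, before the constant in $\eta$ is chosen, and distinguish three cases.

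\emph{Case $v\le c_0b$.} Split the integral $m_2$ at $|t-E|=r$ and $|t-E|=2b$, where $0<r\le b$. The outer part is at most $4m_2(E_*)$. By (\ref{sqrt}),
$$m_2\le r^2m_4+C(rb)^{-1/2}.$$
The choice $r=4C^2v^2/b\le b$ gives $m_4\ge cb^2v^{-5}$. By (\ref{v}), $v''\le(-cb^2+3\eta^2)/v\le-\eta$.

\emph{Case $c_0b\le v\le c_0R$.} By (\ref{gam}), for every $r>0$,
$$m_2\le r^2m_4+\frac{CM}{Rr}+\frac CR .$$
The last term is at most $m_2/4$. The choice $r=4CMv/R$ gives $m_4\ge cR^2M^{-2}v^{-3}\ge cM^{-1}v^{-3}$. Thus $v''\le-cv/M+3\eta^2/v\le-\eta$.

\emph{Case $v\ge c_0R$.} Now $|m_3|\lesssim\eta R^{-3}$. By (\ref{low}), $\gamma\ge R$ on $(-2R^2,-R^2)$, so that the region $t<E$ contributes at most $-cR^{-3}$ to $m_3$. The region $t>E$ must then contribute at least $cR^{-3}/2$. By (\ref{gam}), the region $t>E+r$ contributes $O(M/(Rr^2))$. Taking for $r$ a large multiple of $\sqrt MR$, we obtain $m_4\gtrsim R^{-3}/r\gtrsim M^{-1/2}R^{-4}$. Thus $v''\le-cM^{-1/2}+3\eta^2/c_0\le-\eta$. This proves (\ref{claim}).
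\end{proof}

Let $\pi_z$ be the orthogonal projection of $L^2(0,1)$ onto the two-dimensional space of solutions of $hy=zy$. Put $[f]_l=\sup_{z\in\D_6}\|\pi_zf\|_{L^2}\le\|f\|_{L^2}$.

\begin{lemma}\label{amp}
On each of the intervals $(0,\pi)$ and $(-\pi,0)$, the supremum and the total variation of $\la P_l(k)f_1,f_2\ra$ are at most $C[f_1]_l[f_2]_l$. Moreover, $\sum_l[f]_l^2\lesssim M\|f\|^2_{L^2}$.
\end{lemma}

\begin{proof}
Let $K(z)f$ solve $(h-z)y=f$ with zero Cauchy data at $0$, and let $Z(z)f\in\mathbb C^2$ be its Cauchy data at $1$. Let $Y(z)$ map Cauchy data at $0$ to the solution of $hy=zy$, and let $\mathcal M(z)$ be the monodromy matrix. Solving the boundary condition gives $(h(k)-z)^{-1}=K+Y(e^{ik}-\mathcal M)^{-1}Z$, that is,
\begin{equation}\label{res}
(2\cos k-D)(h(k)-z)^{-1}=(2\cos k-D)K+B_0+e^{-ik}B_1,
\end{equation}
with $B_0=YZ$ and $B_1=-Y\mathcal M^{-1}Z$. By Green's formula, $Zf$ depends only on the integrals of $f$ against solutions of $hy=zy$. Hence $B_j(z)=\pi_zB_j(z)\pi_{\bar z}$.

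For real $k$, the expression (\ref{res}) is entire in $z$, and its norm is at most $C/|\im z|$ on $\D_{10}$. Multiply it by $(z-z_-)(z-z_+)$, where $z_\pm$ are the real points of $\partial\D_9$. The product is $O(b)$ on $\partial\D_9$, so the maximum principle shows that (\ref{res}) is $O(1/b)$ on $\D_6$. The same holds for its Fourier coefficients in $k$, which are $K$, $B_0-DK$ and $B_1+K$. Thus $\|B_j\|\lesssim1/b$ on $\D_6$.

Taking the residue at $z=E_l(k)$, we obtain
$$P_l(k)=\frac{B_0+DB_1/2}{D'}\pm\frac i2\,|E_l'(k)|\,B_1,$$
where the sign is fixed on each of the two intervals. Normalize $[f_1]_l=[f_2]_l=1$, so that $|\la P_l(k)f_1,f_2\ra|\le1$. The matrix element of the second term has bounded supremum and variation, by Lemma \ref{phase}(ii) and Cauchy's estimate.

The matrix element of the first term is therefore bounded on $I$. It has the form $p/q$, where $p$ and $q=bD'$ are analytic and bounded on $\D_6$, and $|q(E_0)|=4$ at some $E_0\in I$. Treating real and imaginary parts separately, we may assume that $p$ is real on $I$. Let $y_0=p(E_0)/q(E_0)$. For bounded real $y$, Jensen's formula centered at $E_0$ shows that $p-yq$ has at most $C+C\log_+(1/|y-y_0|)$ zeros on $I$. The variation of $p/q$ is the integral of this number of zeros over $y$, and so it is bounded.

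Finally, $I_l\subset[\pi^2(l-1)^2,\pi^2l^2+M]$. If $l\ge CM$ with $C$ large and $z\in\D_6$, then $\sqrt z=\pi l+O(1)$. The Volterra equation gives two solutions $e^{\pm i\sqrt zx}+O(M/l)$, whose Gram matrix is uniformly positive. With $\hat f$ the Fourier transform of $f$, we get
$$[f]_l\lesssim\sum_\pm\sup_{|\zeta\pm\pi l|\le C}|\hat f(\zeta)|+\frac Ml\|f\|_{L^2}.$$
By subharmonicity and Plancherel's theorem, the squares of the suprema sum to $O(\|f\|^2_{L^2})$. The squares of the last terms, and the bands with $l<CM$, contribute $O(M\|f\|^2_{L^2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hill}]
After identifying both cells with $(0,1)$, the matrix element between $f_1$ and $f_2$ equals
\begin{equation}\label{floquet}
\frac1{2\pi}\sum_{l\in\Lambda}\int_{-\pi}^{\pi}e^{ik(n-m)-itE_l(k)}\la P_l(k)f_1,f_2\ra\,dk .
\end{equation}
We use van der Corput's lemma \cite[Ch.~VIII]{St}: if $|\varphi^{(j)}|\ge\lambda$ on an interval, with $\varphi'$ monotone when $j=1$, then $|\int e^{i\varphi}F|\le C_j\lambda^{-1/j}(\sup|F|+\operatorname{Var}F)$. By Lemmas \ref{phase}(iii) and \ref{amp}, the $l$-th integral is at most $C(\eta|t|)^{-1/3}[f_1]_l[f_2]_l$.

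Alternatively, include $e^{ik(n-m)}$ in the amplitude. Estimate the integral trivially within distance $(b|t|)^{-1/2}$ of $0$ and $\pm\pi$, and use $j=1$ and Lemma \ref{phase}(ii) elsewhere. This gives the bound $C\la n-m\ra(b|t|)^{-1/2}[f_1]_l[f_2]_l$. In both cases, summation over $l$ costs a factor $M$ by Lemma \ref{amp}.
\end{proof}

We return to the potential (\ref{V}) and to three dimensions. On a time interval, define
$$S=L^4X^4\cap L^2X_-\cap L^\infty X^\infty,\qquad S^*=L^{4/3}X^{4/3}+L^2X_+,$$
and let $\K F(T)=-i\int_0^Te^{-i(T-T')A}F(T')\,dT'$.

\begin{lemma}\label{strichartz}
Uniformly in $\eps$, and on the whole half-line $T\ge0$,
\begin{gather}
\|e^{-iTA}\|_{X^1\to X^\infty}\lesssim\la T\ra^{-1},\qquad\|e^{-iTA}\|_{X_+\to X_-}\lesssim\la T\ra^{-3/2},\label{decay}\\
\|e^{-iTA}f\|_S\lesssim\|f\|_2,\qquad\|\K F\|_S+\|\K F\|_{L^\infty X^2}\lesssim\|F\|_{S^*},\label{str}
\end{gather}
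and $e^{iTA}\K F(T)$ converges in $X^2$ as $T\to\infty$. The same statements hold for $A_0$ in the corresponding sequence spaces. Moreover,
\begin{gather}
\|\K\Pi^\perp F\|_{L^\infty X^2}\le o(1)\|F\|_{L^{4/3}X^{4/3}},\label{gain}\\
\int_0^\infty\|e^{-iTA}-\W e^{-iTA_0}\W^*\|_{X_+\to X_-}\,dT=o(1).\label{compare}
\end{gather}
\end{lemma}

\begin{proof}
Consider first one dimension, with $t=T/\mu$. For $l\le l_*$, apply van der Corput's lemma to the $l$-th term of (\ref{floquet}), using Proposition \ref{bands}(ii) for the phase and Lemma \ref{amp} for the amplitude. This gives the cell-to-cell bound
\begin{equation}\label{oned}
C\min\big\{\la\lambda T\ra^{-1/3},\ \la n-m\ra\la\lambda T\ra^{-1/2}\big\}
\end{equation}
with $\lambda=\mu_l/\mu$. Rescaling to unit period gives $M=C\eps^{-4}$, multiplies the band lengths by $\eps^{-2}$, and multiplies time by $\eps^2$. Hence Propositions \ref{bands} and \ref{hill} give (\ref{oned}) with $\lambda=1/\eps$ for the sum of all bands $l>l_*$. In summary, (\ref{oned}) holds with $\lambda=1$ for the first band, and with some $\lambda=\lambda_\eps\to\infty$ for its complement.

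The group $e^{-iTA}$ commutes with $H$ and is a tensor product of three one-dimensional groups. Since $\sum_{n,m}\la n\ra^{-10}\la m\ra^{-10}\la n-m\ra^6<\infty$, we obtain (\ref{decay}). The projection $\Pi^\perp$ is a sum of tensor products, each containing the complement of the first band at least once. Therefore
\begin{equation}\label{perp}
\|e^{-iTA}\Pi^\perp\|_{X^1\to X^\infty}\lesssim\lambda_\eps^{-1/3}|T|^{-1},\qquad\|e^{-iTA}\Pi^\perp\|_{X_+\to X_-}\lesssim\la T\ra^{-1}\la\lambda_\eps T\ra^{-1/2}.
\end{equation}
As $e^{-iTA}\Pi=\W e^{-iTA_\eps}\W^*$ and $A_\eps\to A_0$, the bounds (\ref{decay}) pass to $A_0$ (for the first one, see also \cite{SK}). Dominated convergence then gives (\ref{compare}).

By interpolation, $\|e^{-iTA}\|_{X^{4/3}\to X^4}\lesssim|T|^{-1/2}$. The Hardy--Littlewood--Sobolev and Young inequalities bound $\K$ from $L^{4/3}X^{4/3}$ to $L^4X^4$ and from $L^2X_+$ to $L^2X_-$, also without the restriction $T'<T$. The $TT^*$ argument gives the homogeneous bounds and their duals, and hence the bound in $L^\infty X^2$ and the convergence. Applied to (\ref{perp}), it gives (\ref{gain}). The two mixed bounds in (\ref{str}) follow from the Christ--Kiselev lemma \cite{CK}: an integral operator that is bounded from $L^p$ to $L^q$ with $p<q$ remains bounded when its kernel is restricted to $T'<T$.
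\end{proof}

\section{Bounds on the remainder terms}

In the central estimate, the radiation may be large in $X^2$. Only its future linear evolution has to be small in $S$.

\begin{proposition}\label{key}
Let $\Phi$ be zero or a stable lattice soliton. There are $\delta_2,C>0$ such that the following holds for small $\eps$. If $\psi(0)=\Psi_{\omega_*}+f$ with $f\in X^2$ and $\delta=\|e^{-iTA}f\|_{S(0,\infty)}\le\delta_2$, then $\psi$ exists for all $T\ge0$, satisfies (\ref{scatter}), and
$$|\omega_+-\omega_*|+\|\psi_+-f\|_2+\sup_{T\ge0}\|\psi(T)-e^{-i\theta(T)}\Psi_{\omega_*}-e^{-iTA}f\|_2\le C\delta .$$
\end{proposition}

\begin{proof}
If $\Phi=0$, Lemmas \ref{algebra} and \ref{strichartz} give $\|\psi\|_S\le\delta+C\|\psi\|_S^3$ on every interval of existence. Hence $\|\psi\|_S\le2\delta$ and $\|\N(\psi)\|_{S^*}\lesssim\delta^3$, and the claims follow from Lemma \ref{strichartz}. Let now $\Phi\ne0$.

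\emph{Step 1: modulation.} Write $\Psi=\Psi_{\omega(T)}$, with primes for derivatives in $\omega$, and decompose
\begin{equation}\label{orth}
\psi=e^{-i\theta(T)}(\Psi+\zeta),\qquad\re\la\zeta,\Psi\ra=\im\la\zeta,\Psi'\ra=0 .
\end{equation}
These conditions depend continuously on $\psi\in X_-$. At $\zeta=0$, their Jacobian in $(\omega,\theta)$ is $\la\Psi,\Psi'\ra\operatorname{diag}(-1,1)$, which is uniformly invertible. Since $\|f\|_-\lesssim\delta$, the decomposition exists at $T=0$ with $|\theta(0)|+|\omega(0)-\omega_*|\lesssim\delta$. Thus $f_1=e^{-i\theta(0)}\zeta(0)$ satisfies $\|f_1-f\|_2\lesssim\delta$. The decomposition persists with $C^1$ parameters as long as
$$s=\|\zeta\|_{S(0,T_1)}+\sup_{[0,T_1]}|\omega-\omega_*|$$
is small, and we work on such an interval $[0,T_1]$.

Put $\alpha=\dot\theta-\omega$, $B_\omega\zeta=\sigma\beta^{-1}\Psi_\omega^2(2\zeta+\bar\zeta)$ and $N=\N(\Psi+\zeta)-\N(\Psi)-B_\omega\zeta$. Then
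\begin{equation}\label{zeta}
i\dot\zeta=(A-\dot\theta)\zeta+B_\omega\zeta+N-\alpha\Psi-i\dot\omega\Psi' .
\end{equation}
Differentiate the conditions (\ref{orth}), and use the identities
$$(A-\omega+\sigma\beta^{-1}\Psi^2)\Psi=0,\qquad(A-\omega+3\sigma\beta^{-1}\Psi^2)\Psi'=\Psi .$$
The terms containing $A$ cancel, and we obtain
\begin{equation}\label{mod}
\begin{aligned}
\dot\omega\,\big(\la\Psi,\Psi'\ra-\re\la\zeta,\Psi'\ra\big)+\alpha\im\la\zeta,\Psi\ra&=\im\la N,\Psi\ra,\\
\alpha\,\big(\la\Psi,\Psi'\ra+\re\la\zeta,\Psi'\ra\big)+\dot\omega\im\la\zeta,\Psi''\ra&=\re\la N,\Psi'\ra .
\end{aligned}
\end{equation}
Since $\Psi$, $\Psi'$ and $\Psi''$ are bounded in $X_{10}$, this gives $|\dot\omega|+|\alpha|\lesssim\|\zeta\|_-^2$. Hence
\begin{equation}\label{par}
\|\dot\omega\|_{L^1}\lesssim s^2,\qquad\sup|\dot\theta-\omega_*|\lesssim s .
\end{equation}

Let $B=B_{\omega_*}$, which is bounded from $X_-$ to $X_+$. Lemma \ref{algebra} gives
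$$\|N-\N(\zeta)\|_++\|(B_\omega-B)\zeta\|_+\lesssim s\|\zeta\|_-,\qquad\|\N(\zeta)\|_{4/3}\lesssim\|\zeta\|_4^3 .$$
Therefore (\ref{zeta}) takes the integral form
\begin{equation}\label{duhamel}
\zeta=e^{i\theta}e^{-iTA}f_1+e^{i\theta}\K\big(e^{-i\theta}(B\zeta+G)\big),\qquad\|G\|_{S^*}\lesssim s^2 .
\end{equation}

\emph{Step 2: local decay.} The term $B\zeta$ is not small, and we control it by comparison with the lattice. Define
$$a(T)=-i\int_0^Te^{-i(T-T')(A_0-\omega_*)}\W^*B\zeta(T')\,dT',\qquad\varrho=\zeta-\W a .$$
Then $\|a\|_{L^2\ell_-}\lesssim s$. By (\ref{par}),
$$\big|e^{i(\theta(T)-\theta(T'))}-e^{i\omega_*(T-T')}\big|\lesssim\min(1,s|T-T'|),$$
and $\int_0^\infty\la T\ra^{-3/2}\min(1,sT)\,dT\lesssim s^{1/2}$. Subtracting $\W a$ from (\ref{duhamel}) and using (\ref{decay}), (\ref{str}), (\ref{compare}) and Young's inequality, we find
$$\|\varrho\|_{L^2X_-}\lesssim\mathcal E,\qquad\mathcal E:=\delta+o(1)s+s^{3/2}.$$
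The sequence $a$ solves (\ref{lin}) with
$$F=\W^*B\varrho+\big(\W^*B\W a-\sigma\Phi^2(2a+\bar a)\big).$$
Lemmas \ref{algebra} and \ref{soliton} give $\|F\|_{L^2\ell_+}\lesssim\mathcal E$. By (\ref{orth}),
$$\re\la a,\Phi\ra=\re\la\zeta,\W\Phi-\Psi\ra-\re\la\varrho,\W\Phi\ra .$$
This is $O(\mathcal E)$ in $L^2$, because $\|\W\Phi-\Psi\|_+\lesssim o(1)+s$. The same argument applies to $\im\la a,\Phi'\ra$. Property (S2) now gives $\|a\|_{L^2\ell_-}\lesssim\mathcal E$, and so $\|\zeta\|_{L^2X_-}\lesssim\mathcal E$.

\emph{Step 3: conclusion.} We have shown that $\|B\zeta+G\|_{S^*}\lesssim\mathcal E$. By (\ref{str}), (\ref{par}) and (\ref{duhamel}),
$$s\le C\big(\delta+o(1)s+s^{3/2}\big),$$
uniformly in $T_1$. For small $\eps$ and $\delta_2$, continuity in $T_1$ yields $s\lesssim\delta$. Then (\ref{duhamel}) gives $\|e^{-i\theta}\zeta-e^{-iTA}f\|_2\lesssim\delta$, so that the solution is global. By (\ref{par}), $\omega(T)$ has a limit $\omega_+$. By Lemma \ref{strichartz}, $e^{iTA}e^{-i\theta}\zeta$ has a limit $\psi_+$ in $X^2$. The stated bounds follow.
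\end{proof}

Theorem \ref{stab} follows at once from Proposition \ref{key} and (\ref{str}). For Theorem \ref{main}, we also need the finite-time approximation, which is the analogue of the results of \cite{PS,Sa} in the present norms.

\begin{lemma}\label{finite}
Let $\|\psi(0)-\W\phi(0)\|_2\to0$ and fix $T_0>0$. Then $\psi$ exists on $[0,T_0]$ for small $\eps$, and $\sup_{[0,T_0]}\|\psi-\W\phi\|_2\to0$.
\end{lemma}

\begin{proof}
As long as $T\le T_0$ and $\|\psi-\W\phi\|_2\le1$, the norm $\|\N(\psi)\|_{4/3}$ is bounded. Hence $\|\Pi^\perp\psi\|_2=o(1)$ by (\ref{gain}). By Lemma \ref{algebra}(ii), the sequence $\W^*\psi$ then solves (\ref{DNLS}) with an error $o(1)$ in $\ell^2$. Gronwall's inequality gives $\|\W^*\psi-\phi\|_{\ell^2}=o(1)$, and a continuity argument completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small $\delta>0$. Approximate $\phi_+$ in $\ell^2$ by a finitely supported sequence. By (\ref{decay}) and (\ref{str}), there is an $\eps$-independent $T_0$ such that
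$$\|e^{-iTA}\W\phi_+\|_{S(T_0,\infty)}\le\delta .$$
Increasing $T_0$, we arrange that $\|e^{-iTA_0}\phi_+\|_{\ell^\infty}$ and the norm in (\ref{resolve}) are at most $\delta$ for $T\ge T_0$. By Lemmas \ref{soliton} and \ref{finite} and the convergence $A_\eps\to A_0$, we have for small $\eps$
$$\psi(T_0)=e^{-i\theta_0(T_0)}\Psi_{\omega_*}+f,\qquad\|f-e^{-iT_0A}\W\phi_+\|_2\lesssim\delta .$$
After a constant phase rotation, Proposition \ref{key} applies from time $T_0$. It gives global existence, a uniform bound on $\|\psi\|_2$, the limit (\ref{scatter}), and $|\omega_+-\omega_*|+\|\psi_+-\W\phi_+\|_2\lesssim\delta$. For $T\ge T_0$ we also obtain
$$\|\psi(T)-e^{-i\theta(T)}\W\Phi\|_\infty+\|\W\phi(T)-e^{-i\theta_0(T)}\W\Phi\|_\infty\lesssim\delta .$$
Take $\vartheta=\theta_0-\theta$ for $T\ge T_0$ (or $\vartheta=0$ if $\Phi=0$), and use Lemma \ref{finite} with $\vartheta=0$ for $T\le T_0$. Letting $\delta\to0$ slowly as $\eps\to0$ proves (\ref{uniform}) for $p=\infty$, together with the convergence of $(\omega_+,\psi_+)$. Interpolation with the bound in $X^2$ covers all $p>2$.
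\end{proof}

\section{Bounds near single-site solitons}

This section deals only with the lattice, and $S$, $S^*$ denote the corresponding spaces of sequences. We begin with the linear equation with a Dirichlet condition at the origin.

\begin{lemma}\label{dirichlet}
Let $y\in C([0,T_1],\ell^2)$ satisfy $y_0=0$ and $i\dot y_n=(A_0y)_n+F_n$ for $n\ne0$. Then
$$\|y\|_S\lesssim\|y(0)\|_{\ell^2}+\|F\|_{S^*},$$
uniformly in $T_1$. If this holds on $[0,\infty)$ with $F\in S^*$, then $e^{iTA_0}y(T)$ converges in $\ell^2$.
\end{lemma}

\begin{proof}
We may take $F_0=0$. Extend $F$ by zero beyond $T_1$, and continue $y$ by the same Dirichlet problem. Then
\begin{equation}\label{source}
i\dot y=A_0y+F-(A_0y)_0\,e_0 .
\end{equation}
Let $Y$ solve $i\dot Y=A_0Y+F$ with $Y(0)=y(0)$. Take the transform $\hat y(z)=\int_0^\infty e^{izT}y\,dT$ for $\im z>0$. By (\ref{source}), $\hat y-\hat Y$ is a multiple of $(A_0-z)^{-1}e_0$, and the condition $\hat y_0=0$ gives
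$$\hat y=\hat Y-\frac{(A_0-z)^{-1}e_0}{\Gamma(z)}\,\hat Y_0,\qquad\Gamma(z)=\la(A_0-z)^{-1}e_0,e_0\ra .$$
By (\ref{decay}), both $(A_0-z)^{-1}e_0\in\ell_-$ and $\Gamma$ extend continuously to $\im z\ge0$.

The function $\Gamma$ has no zeros there. Indeed, $\im\Gamma>0$ for $\im z>0$. The same is true on $(-6,6)$, where the spectral density is a convolution of three densities that are bounded below on $(-2,2)$. For real $z$ with $|z|\ge6$, the spectral integral for $\Gamma$ has an integrand of one sign.

The quotient $(A_0-z)^{-1}e_0/\Gamma(z)$ tends to $e_0$ at infinity, so it is bounded in $\ell_-$. Plancherel's theorem gives $\|y\|_{L^2\ell_-}\lesssim\|Y\|_{L^2\ell_-}$. This controls the last term of (\ref{source}) in $L^2\ell_+$, and both claims follow from Lemma \ref{strichartz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{single}]
(i) With $\Phi=rq$ and $\omega_*=\sigma r^2$, the stationary equation becomes $q^3-q+\sigma r^{-2}A_0q=0$. For $r^{-2}=0$ it has the nondegenerate solution $q=e_0$. The implicit function theorem gives a solution that is analytic in $r^{-2}$, and in $\ell^2_{10}$
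\begin{equation}\label{expansion}
\Phi^r=re_0+O(r^{-1}),\qquad\partial_r\Phi^r=e_0+O(r^{-2}),\qquad\partial_r^2\Phi^r=O(r^{-3}).
\end{equation}
The operator $L_+=\sigma r^2(3q^2-1)+A_0$ is invertible, and $\Phi'=\partial_r\Phi^r/(2\sigma r)$. This proves (S1).

By (\ref{expansion}), every sequence $a$ satisfies
\begin{equation}\label{center}
|a_0|\le Cr^{-2}\|a\|_-+r^{-1}|\re\la a,\Phi^r\ra|+|\im\la a,\partial_r\Phi^r\ra| .
\end{equation}
If $a$ solves (\ref{lin}), then Lemma \ref{dirichlet} applies to $y=e^{-i\omega_*T}(a-a_0e_0)$. Away from $n=0$, its source is bounded in $\ell_+$ by $C|a_0|+Cr^{-2}\|a\|_-+\|F\|_+$. For large $r$, the terms $r^{-2}\|a\|_-$ here and in (\ref{center}) can be absorbed, and (S2) follows.

(ii) This is the argument for $\Phi=0$ in Proposition \ref{key}, applied on the lattice.

(iii) All constants below are independent of $r_*$. Put $\delta=\delta_1+1/r_*$ and decompose
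$$\phi=e^{-i\theta(T)}(\Phi^{r(T)}+a),\qquad r^{-1}\re\la a,\Phi^r\ra=\im\la a,\partial_r\Phi^r\ra=0 .$$
For $|r-r_*|\le1$, the Jacobian of these conditions in the variables $(r,r_*\theta)$ is $\operatorname{diag}(-1,1)+O(\|a\|_-+1/r_*)$. Thus the decomposition exists initially, with $\|a(0)\|_{\ell^2}+|r(0)-r_*|\lesssim\delta$. It persists while $s=\|a\|_{S(0,T_1)}$ is small and $|r-r_*|<1$. By (\ref{center}), $|a_0|\lesssim r^{-2}\|a\|_-$.

Equations (\ref{zeta}) and (\ref{mod}) hold on the lattice with $\alpha=\dot\theta-\sigma r^2$, with $\dot r$ in place of $\dot\omega$, and with primes denoting $\partial_r$. In (\ref{mod}), the diagonal coefficients are $r+O(1)$, the other coefficients are $O(r\|a\|_-)$, and the right-hand sides are $O(r^2|a_0|^2+r\|a\|_-^2)$. Hence $|\dot r|+|\alpha|\lesssim\|a\|_-^2$.

Apply Lemma \ref{dirichlet} to $y=e^{-i\theta}(a-a_0e_0)$. Apart from the cubic term $\sigma|a|^2a$, each term of its source at $n\ne0$ contains $a_0$, or an entry of $\Phi^r$ or $\partial_r\Phi^r$ away from the origin. By (\ref{expansion}), these terms are $O(r^{-1}\|a\|_-)$ in $\ell_+$. Therefore
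$$s\lesssim\delta+s/r_*+s^3,\qquad\|\dot r\|_{L^1}\lesssim s^2 .$$
For small $\delta_1$ and large $r_0$, a continuity argument gives $s\lesssim\delta$ and $|r-r_*|\le C\delta<1$ for all times. Thus $r(T)$ converges, and $e^{iTA_0}y$ converges by Lemma \ref{dirichlet}. By (\ref{decay}) and density, $\|y(T)\|_-\to0$, and hence $a_0(T)\to0$. This is (\ref{resolve}).
\end{proof}

\end{document}
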